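\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\ff{{\mathcal F}}
\def\mm{{\mathcal M}}
\def\xx{{\mathcal X}}
\def\yy{{\mathcal Y}}
\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{\,{\mathrm d}}
\def\one{{\mathbf 1}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\newcommand{\norm}[1]{\|#1\|}

\newenvironment{definition}{\vskip3pt\noindent\textbf{Definition.}\ }{\vskip3pt}
\newenvironment{remark}{\vskip3pt\noindent\textbf{Remark.}\ }{\vskip3pt}
\newenvironment{example}{\vskip3pt\noindent\textbf{Example.}\ }{\vskip3pt}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp annihilation constants for the Fourier-Bessel transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
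Ghobber and Jaming proved that two sets $S,\Sigma$ of finite Lebesgue measure form a strong annihilating pair for the Fourier-Bessel transform of order $\alpha$, with no general estimate of the constant. We show that the constant is at most $C\exp\bigl(C(N+|\alpha|^{1/4}N^{3/4})\bigr)$, where $N=|S||\Sigma|$ and $C$ is absolute. This is optimal, up to the value of $C$, for all $\alpha\geq-1/2$ and all $N$. We deduce the optimal bound in terms of the natural weighted measure, uniformly in $\alpha$. The method also proves the conjectured sharp form of Nazarov's uncertainty principle for arbitrary sets in the plane, and for radial sets in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

An uncertainty principle limits the extent to which a function and its Fourier transform can be localized at the same time; the book \cite{HJ} describes many statements of this kind. In this paper the transform is the Fourier-Bessel (or Hankel) transform, and we ask how much of the $L^2$ mass of a function and of its transform must lie outside two given sets of finite measure.

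We first fix some notation. Let $\alpha\geq-1/2$, let $\mathrm d\mu_\alpha(x)=(2\pi)^{\alpha+1}x^{2\alpha+1}\d x$ on $\R^+$, and put $L^2_\alpha=L^2(\R^+,\mu_\alpha)$. With $j_\alpha(t)=t^{-\alpha}J_\alpha(t)$, where $J_\alpha$ is the Bessel function of the first kind, the formula
$$
\ff_\alpha(f)(y)=\int_0^\infty f(x)j_\alpha(2\pi xy)\d\mu_\alpha(x)
$$
defines a unitary operator on $L^2_\alpha$. The Lebesgue measure of a set $S$ is written $|S|$.

\begin{definition}
The \emph{annihilation constant} $C_\alpha(S,\Sigma)$ of two measurable sets $S,\Sigma\subset\R^+$ is the least $K\in[0,+\infty]$ such that, for all $f\in L^2_\alpha$,
$$
\norm{f}_{L^2_\alpha}\leq K\bigl(\norm{f}_{L^2_\alpha(S^c)}+\norm{\ff_\alpha(f)}_{L^2_\alpha(\Sigma^c)}\bigr).
$$
The pair $(S,\Sigma)$ is \emph{strongly annihilating} if this constant is finite.
\end{definition}

For the Euclidean Fourier transform, pairs of sets of finite measure are strongly annihilating by the theorems of Benedicks \cite{Be} and Amrein-Berthier \cite{AB}. Nazarov \cite{Na} found the optimal constant $Ce^{C|S||\Sigma|}$ on the line. For the Fourier-Bessel transform, Ghobber and Jaming \cite{GJ1} proved that $C_\alpha(S,\Sigma)<+\infty$ whenever $|S|$ and $|\Sigma|$ are finite. They estimated the constant in two cases: when $|S||\Sigma|$ is small, and when $2\alpha+2$ is an integer, where radial functions give a bound $c_\alpha\exp(c_\alpha\mu_\alpha(S)\mu_\alpha(\Sigma))$. They left the general estimate open.

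Their theorem was later extended to other integral operators \cite{GJ3}. Quantitative results are known for spectra with additional structure: see \cite{GJ2} for bounded spectra, Jaye and Sethi \cite{JS} for spectra in $[R,R+1]$ uniformly in $R$, and \cite{ZWD} for fractal sets. We know of no earlier estimate valid for all orders and all sets of finite measure. Our main result gives the optimal one, including its dependence on the order.

\medskip

\noindent{\bf Theorem A.}\\
{\sl There are absolute constants $c,C>0$ such that, for every $\alpha\geq-1/2$ and every $N>0$,
$$
c\,e^{c(N+|\alpha|^{1/4}N^{3/4})}\leq\sup_{|S||\Sigma|=N}C_\alpha(S,\Sigma)\leq C\,e^{C(N+|\alpha|^{1/4}N^{3/4})}.
$$}

Thus Nazarov's inequality holds for each fixed order, but not uniformly in the order. The extra term comes from the turning point $t\approx\alpha$ of $J_\alpha(t)$. It disappears when the sets are measured with $\mu_\alpha$.

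\medskip

\noindent{\bf Theorem B.}\\
{\sl There is an absolute constant $C$ such that, for every $\alpha\geq-1/2$ and all sets $S,\Sigma\subset\R^+$ of finite $\mu_\alpha$-measure,
$$
C_\alpha(S,\Sigma)\leq C\exp\Bigl(C\bigl(\mu_\alpha(S)\mu_\alpha(\Sigma)\bigr)^{\frac1{2\alpha+2}}\Bigr).
$$}

The exponent $1/(2\alpha+2)$ is optimal. Its counterpart in $\R^d$ is a conjecture, stated in \cite{Ja} and again in \cite{GJ1}: the constant for the Fourier transform should be $C_d\exp(C_d(|S||\Sigma|)^{1/d})$. The best bound we know of is due to Jaming \cite{Ja} (see also the recent account in \cite{GY}). Its exponent is
$$
C_d\min\bigl(|S||\Sigma|,\ |S|^{1/d}w(\Sigma),\ w(S)|\Sigma|^{1/d}\bigr),
$$
where $w$ is the mean width. In terms of the measures alone, this is linear in $|S||\Sigma|$.

\medskip

\noindent{\bf Theorem C.}\\
{\sl Let $d\geq2$ and let $S,\Sigma\subset\R^d$ have finite measure. Then, for every $F\in L^2(\R^d)$,
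$$
\norm{F}_{L^2(\R^d)}\leq C_d\,e^{C_d(|S||\Sigma|)^{1/2}}\bigl(\norm{F}_{L^2(S^c)}+\norm{\widehat F}_{L^2(\Sigma^c)}\bigr).
$$
If the sets $S$ and $\Sigma$ are radial, $(|S||\Sigma|)^{1/2}$ may be replaced by $(|S||\Sigma|)^{1/d}$, still for every $F$.}

\medskip

This proves the conjecture in the plane, and for radial sets in every dimension. We do not prove it for general sets when $d\geq3$. We also answer, in the negative, a question of \cite{GJ1} on radial sets whose sets of radii have finite length.

Nazarov's proof relies on the Poisson summation formula, which we cannot use here. Instead we apply his theorem locally, on intervals so short that the Bessel kernel has a narrow Fourier spectrum on each of them. The idea of comparing with a Euclidean inequality for spectra made of several intervals is already present in \cite{JS}. We then control the function and its transform alternately, beginning with the intervals in which $S$ and $\Sigma$ are sparsest, in the manner of the iterative decoding of a product code. The losses in the successive steps form a convergent product.

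The paper is organized as follows. Section 2 contains notation and preliminary lemmas. The local inequality is proved in Section 3, Theorems A and B in Section 4, and Theorem C in Section 5.

\section{Preliminaries}

\subsection{Generalities}

The letters $c,C$ denote positive absolute constants that may change from line to line. We write $\norm{\cdot}$ for the $L^2$ norm with respect to Lebesgue measure, and $\norm{\cdot}_E$ for the same norm on $E$.

It is convenient to replace $\ff_\alpha$ by
$$
Hf(y)=H_\alpha f(y)=\int_0^\infty k(xy)f(x)\d x,\qquad k(t)=\sqrt t\,J_\alpha(t),
$$
which is a unitary involution of $L^2(\R^+)$. The isometry $f\mapsto x^{\alpha+1/2}f(x/\sqrt{2\pi})$ carries $\ff_\alpha$ to $H$ and dilates both sets by $\sqrt{2\pi}$. It is therefore enough to prove Theorem A for $H$. The annihilation constant does not change if $(S,\Sigma)$ is replaced by $(tS,t^{-1}\Sigma)$. We set
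$$
W=W(\alpha,N)=N+|\alpha|^{1/4}N^{3/4}.
$$

We normalize the Fourier transform by $\widehat F(\xi)=(2\pi)^{-d/2}\int F(x)e^{-i\langle x,\xi\rangle}\d x$. For $\Omega\subset\R$, let $Q_\Omega$ be the orthogonal projection onto the functions with spectrum in $\Omega$. Nazarov's theorem \cite{Na} states that, for $E,\Omega\subset\R$ of finite measure and $w\in L^2(\R)$,
\begin{equation}\label{eq:naz}
\norm{w}^2\leq Ce^{C|E||\Omega|}\bigl(\norm{w}_{E^c}^2+\norm{(1-Q_\Omega)w}^2\bigr).
\end{equation}
If $w$ vanishes outside $E$, then $\norm{(1-Q_\Omega)w}^2=\langle(1-Q_\Omega)w,w\rangle\leq\norm{(1-Q_\Omega)w}_E\norm{w}$. For such $w$ we obtain
\begin{equation}\label{eq:naz2}
\norm{w}\leq Ce^{C|E||\Omega|}\norm{(1-Q_\Omega)w}_E.
\end{equation}
It will be important that the last norm is taken over $E$ only.

\subsection{The size of the kernel}

Let $\gamma=\sqrt{\max(\alpha^2-1/4,0)}$. We use two known inequalities, valid for $t>0$. If $|\alpha|\leq1/2$, then $tJ_\alpha(t)^2\leq2/\pi$ \cite[Theorem 7.31.2]{Sz}. If $\alpha>1/2$, then $|t^2-\gamma^2|^{1/2}J_\alpha(t)^2\leq2/\pi$ \cite[Section 3]{Kr}. Put
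$$
b(t)=1+\Bigl(\frac{\gamma}{|t-\gamma|}\Bigr)^{1/2}.
$$

\begin{lemma}\label{lem:b}
We have $k^2\leq b$. The mean value of $b$ over an interval is at most $Cb(t)$ for every $t$ in that interval. If $N=|S||\Sigma|$, then
$$
\int_S\int_\Sigma b(xy)\d y\d x\leq CW.
$$
\end{lemma}

\begin{proof}
The first claim follows from $t|t^2-\gamma^2|^{-1/2}\leq(1+\gamma/|t-\gamma|)^{1/2}$. For the others we use
\begin{equation}\label{eq:half}
\int_E|t-t_0|^{-1/2}\d t\leq C|E|^{1/2}.
\end{equation}
Let $t$ lie in an interval of length $l$. If $|t-\gamma|\geq2l$, then $b\leq2b(t)$ on the interval. Otherwise the second claim follows from \eqref{eq:half}.

The part of the double integral where $|xy-\gamma|\geq\gamma/2$ is at most $3N$. The rest of $S\times\Sigma$ is covered by the sets $S_j\times\Sigma_j$, $j\in\Z$, where
$$
S_j=S\cap[2^j,2^{j+1}),\qquad\Sigma_j=\Sigma\cap[\gamma2^{-j-2},\gamma2^{-j+1}).
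$$
Applying \eqref{eq:half} in $y$ or in $x$, we bound the integral of $b(xy)-1$ over $S_j\times\Sigma_j$ by each of
$$
C|S_j|\bigl(\gamma2^{-j}|\Sigma_j|\bigr)^{1/2}\quad\text{and}\quad C|\Sigma_j|\bigl(2^j|S_j|\bigr)^{1/2}.
$$
Their geometric mean is $C\gamma^{1/4}(|S_j||\Sigma_j|)^{3/4}$. Finally,
$$
\sum_j(|S_j||\Sigma_j|)^{3/4}\leq\Bigl(\sum_j(|S_j||\Sigma_j|)^{1/2}\Bigr)^{3/2}\leq(3N)^{3/4}.\qedhere
$$
\end{proof}

\subsection{Functions with bounded spectrum}

We need an inequality of Logvinenko-Sereda type with constants independent of $\alpha$. The proof is the classical subharmonicity argument, as found in \cite{HJ}.

\begin{lemma}\label{lem:ls}
Let $h\in L^2(\R^+)$ vanish outside $[0,L]$, let $u=Hh$, and let $0<|S|<+\infty$. Then $\norm{u}\leq2e^{4L|S|}\norm{u}_{S^c}$.
\end{lemma}

\begin{proof}
For $z\in\C$ put
$$
v(z)=|z|^{\alpha+1/2}\Bigl|\int_0^Lh(y)y^{\alpha+1/2}j_\alpha(zy)\d y\Bigr|.
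$$
Then $v$ is even, $v=|u|$ on $\R^+$, $\log v$ is subharmonic, and $v(z)=O(e^{L|\Im z|})$. Let $P_r$ be the Poisson kernel at height $r$. The Poisson inequality, applied in the half-plane $\Im z>-r/2$ and then in the lower half-plane, gives $\log v\leq Lr+P_r*\log v$ on $\R$.

Take $E=S\cup(-S)$ and $r=|E|$, so that $P_r*\one_E\leq1/2$. For $0<\kappa<1$ let $\omega=\one_{E^c}+\kappa^2\one_E$. Jensen's inequality gives $v^2\leq e^{2Lr}\kappa^{-1}P_r*(\omega v^2)$. Integrating over $\R$,
$$
\norm{v}^2\leq e^{2Lr}\bigl(\kappa^{-1}\norm{v}_{E^c}^2+\kappa\norm{v}^2\bigr).
$$
The lemma follows on taking $\kappa=e^{-2Lr}/2$.
\end{proof}

\subsection{Level sets}

The next two lemmas organize the iteration, both for Theorem A and for Theorem C.

\begin{lemma}\label{lem:level}
Let $s\geq0$ be integrable on a measure space $(X,m)$, and let $\rho>0$. There are sets $X_j\supset X_{j+1}$ and numbers $s_j\geq0$, $j\in\Z$, such that
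$$
m(X_j)\leq\rho2^{-j},\qquad\bigcup_jX_j=\{s>0\},\qquad s\leq s_j\ \text{outside }X_{j+1},
$$
and $\sum_j\rho2^{-j}s_j\leq4\int s\d m$.
\end{lemma}

\begin{proof}
Let $s^*(t)=\inf\{u\geq0:m(\{s>u\})\leq t\}$ be the decreasing rearrangement of $s$. Take $X_j=\{s>s^*(\rho2^{-j})\}$ and $s_j=s^*(\rho2^{-j-1})$. The first three properties hold by construction, since $s^*(t)\to0$ as $t\to+\infty$. The last one follows by comparing the sum with $\int_0^\infty s^*=\int s\d m$.
\end{proof}

\begin{lemma}\label{lem:iter}
Let $(Z_j)_{j\in\Z}$ be nonnegative, nondecreasing and bounded, with limits $Z_{\pm\infty}$. Suppose that
$$
Z_{j+1}-Z_j\leq Ke^{Kt_j}(t_jZ_j+R_j),
$$
where $t_j,R_j\geq0$ and $T=\sum t_j<+\infty$. Then $Z_{+\infty}\leq e^{3KT}\bigl(Z_{-\infty}+K\sum R_j\bigr)$.
\end{lemma}

\begin{proof}
Since $1+Kte^{Kt}\leq e^{2Kt}$, we have $Z_{j+1}\leq e^{2Kt_j}Z_j+Ke^{KT}R_j$. It remains to iterate.
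\end{proof}

\section{A local form of Nazarov's inequality}

\subsection{Windows}

Fix an integer $M\geq2$; the errors in this section will be of size $e^{-M}$. Put
$$
\beta=|\alpha|+M,\qquad\delta=(M/\beta)^{2/3}\leq1,\qquad L=(\beta\delta)^{1/2}=M^{1/3}\beta^{1/6}.
$$
Note that $M=\beta\delta^{3/2}=L^2\delta^{1/2}$ and $L\geq1$.

Let $I_0=[0,L)$. We divide $[L,+\infty)$ into consecutive intervals $I=[x_I,x_I+|I|)$, called \emph{windows}, with
$$
|I|=\tfrac1{10}\min(\delta x_I,L).
$$
The interval $I_0$ is not counted as a window. We have $\delta L/10\leq|I|\leq L/10$. Let $3I=[x_I-|I|,x_I+2|I|]$. If $x\in3I$, then $|I|$ is comparable to $\min(\delta x,L)$. Hence each point belongs to at most $C$ of the intervals $3I$.

For a window $I$, put $\lambda=\lambda_I=M/|I|$. There is a smooth function $0\leq\chi_I\leq1$, equal to $1$ on $I$ and supported in $3I$, such that
$$
|\chi_I^{(l)}|\leq(C_0\lambda)^l\qquad(0\leq l\leq2M),
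$$
with an absolute constant $C_0\geq2$. This is the usual Ehrenpreis cutoff \cite[Section 1.4]{Ho}: convolve the indicator of the concentric double of $I$ with $2M$ copies of a smooth probability density supported in $|x|\leq|I|/(4M)$.

\subsection{The spectrum of the kernel on a window}

The function $u_y(x)=k(xy)$ satisfies
$$
u_y''+(y^2-V)u_y=0,\qquad V(x)=\frac{\alpha^2-1/4}{x^2}.
$$
For a window $I$ and $y>0$, let $\zeta=\sqrt{y^2-V(x_I)}$, which is nonnegative or purely imaginary. Define the (possibly empty) set
$$
\Omega(I,y)=\{\eta\in\R:\ \min_\pm|\eta\pm\zeta|\leq C_1\lambda\},
$$
where the absolute constant $C_1\geq1$ is fixed by the following lemma.

\begin{lemma}\label{lem:spec}
If $C_1$ is large enough, then for every measurable $\Omega\supset\Omega(I,y)$ and every $x\in3I$,
$$
\bigl|(1-Q_\Omega)(\chi_Iu_y)(x)\bigr|\leq e^{-M}b(xy)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $p=V-V(x_I)$. On the disc $|z-x_I|\leq4|I|$ we have $|z|\geq3x_I/5$, so
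$$
|p(z)|\leq38\beta^2|I|x_I^{-3}\leq\beta^2\delta^3|I|^{-2}=\lambda^2.
$$
By Cauchy's inequalities, $|p^{(r)}|\leq r!\,\lambda^2(2|I|)^{-r}$ on $3I$.

For a smooth $\phi$ supported in $3I$, set $[\phi]_n=\max_{l\leq n}(C_0\lambda)^{-l}\norm{\phi^{(l)}}_\infty$. For $l\leq2M$ we have $\binom lr r!\leq(2M)^r$, so Leibniz's formula gives
$$
|(p\phi)^{(l)}|\leq\lambda^2[\phi]_l\sum_{r=0}^l\lambda^r(C_0\lambda)^{l-r}\leq2\lambda^2(C_0\lambda)^l[\phi]_l.
$$

Now fix $\eta\notin\Omega(I,y)$ and let $\Delta=\min_\pm|\eta\pm\zeta|$, so that $\Delta\geq\lambda$. Testing the equation $u_y''+(\zeta^2-p)u_y=0$ against $e^{-i\eta x}\phi$, we find
$$
\int u_ye^{-i\eta x}\phi\d x=\int u_ye^{-i\eta x}T\phi\d x,\qquad T\phi=\frac{\phi''-2i\eta\phi'-p\phi}{\eta^2-\zeta^2}.
$$
The larger of the numbers $|\eta\pm\zeta|$ is at least $\max(|\eta|,\Delta)$. Hence $|\eta^2-\zeta^2|\geq\Delta(|\eta|+\lambda)/2$, and
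$$
[T\phi]_{n-2}\leq C_2\lambda\Delta^{-1}[\phi]_n\qquad(2\leq n\leq2M),
$$
where $C_2$ depends only on $C_0$. We apply $T$ to $\chi_I$ a total of $M$ times and use Lemma \ref{lem:b} on the interval $y\cdot3I$. For every $x\in3I$ this gives
$$
|\widehat{\chi_Iu_y}(\eta)|\leq\Bigl(\frac{C_2\lambda}\Delta\Bigr)^M\int_{3I}|u_y|\leq C\Bigl(\frac{C_2\lambda}\Delta\Bigr)^M|I|\,b(xy)^{1/2}.
$$
Outside $\Omega(I,y)$ we have $\Delta\geq\max(C_1\lambda,\min_\pm|\eta\pm\Re\zeta|)$. The integral of $(C_2\lambda/\Delta)^M$ over $\Omega^c$ is therefore at most $8C_1\lambda(C_2/C_1)^M$. By Fourier inversion,
$$
\bigl|(1-Q_\Omega)(\chi_Iu_y)(x)\bigr|\leq CC_1M(C_2/C_1)^M\,b(xy)^{1/2}.
$$
If $C_1$ is large, the coefficient is at most $e^{-M}$ for all $M\geq2$.
\end{proof}

The lengths of the windows were chosen so that the following bound holds. It is a product of a function of $I$ and a function of $J$.

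\begin{lemma}\label{lem:meas}
Let $I$ be a window, and let $J$ be a window or $I_0$. There is a closed set $\Omega(I,J)$ containing $\Omega(I,y)$ for all $y\in J$, such that
$$
|\Omega(I,J)|\leq CL\Bigl(\frac{|J|}{|I|}\Bigr)^{1/2}\quad\text{if $J$ is a window},\qquad|\Omega(I,I_0)|\leq CL.
$$
\end{lemma}

\begin{proof}
We may assume that $\Omega(I,y_1)\neq\emptyset$ for some $y_1\in J$; otherwise we take the empty set. Let $\xi(y)=\Re\zeta$, and let $\xi_-$ and $\xi_+$ be the infimum and supremum of $\xi$ on $J$. We take
$$
\Omega(I,J)=\{\eta:\ \xi_--C_1\lambda\leq|\eta|\leq\xi_++C_1\lambda\},
$$
and must bound $\lambda$ and $\xi_+-\xi_-$.

We first claim that, for an absolute $c_0>0$,
\begin{equation}\label{eq:three}
|I|=L/10,\qquad\text{or}\qquad\delta\geq c_0,\qquad\text{or}\qquad x_Iy_1\geq\beta/4.
\end{equation}
Indeed, if the first alternative fails, then $\lambda x_I=10\beta\delta^{1/2}$. Since $\Omega(I,y_1)\neq\emptyset$, we have $y_1^2-V(x_I)\geq-C_1^2\lambda^2$, that is,
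$$
(x_Iy_1)^2\geq\alpha^2-\tfrac14-100C_1^2\beta^2\delta.
$$
As $|\alpha|=\beta(1-\delta^{3/2})$ and $\beta\geq2\delta^{-3/2}$, the right-hand side exceeds $\beta^2/16$ when $\delta$ is small. This proves \eqref{eq:three}.

Suppose that $J$ is a window. Then $|I||J|\geq c\delta L^2$. This is clear if one of the two lengths equals $L/10$, or if $\delta\geq c_0$. In the remaining case, \eqref{eq:three} gives
$$
|I||J|=\delta^2x_Ix_J/100\geq c\delta^2\beta=c\delta L^2.
$$
Consequently $\lambda=L^2\delta^{1/2}/|I|\leq CL(|J|/|I|)^{1/2}$.

If $V(x_I)\leq0$, then $\xi$ is $1$-Lipschitz, so $\xi_+-\xi_-\leq|J|$. If $V(x_I)=y_0^2$ with $y_0>0$, then $\xi$ vanishes up to $y_0$ and is concave afterwards, so
$$
\xi_+-\xi_-\leq\xi(y_0+|J|)\leq|J|+(2y_0|J|)^{1/2}.
$$
Here $y_0\leq\beta/x_I\leq L^2/(10|I|)$. Since also $|J|\leq L(|J|/|I|)^{1/2}$, the first estimate follows.

Suppose now that $J=I_0$. Then $\xi_+\leq L+1/(2x_I)\leq2L$. Each alternative in \eqref{eq:three} implies $|I|\geq cL$; for the third one, $\delta x_I\geq\delta\beta/(4L)=L/4$. Hence $\lambda\leq CM/L\leq CL$.
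\end{proof}

\subsection{The local inequality}

Let $S,\Sigma\subset\R^+$ have finite measure. For a window $I$, put
$$
S_I=S\cap3I,\qquad q_I=\int_{S_I}\int_\Sigma b(xy)\d y\d x.
$$
The next proposition shows that, in order to control a function on $I$, one may ignore its transform on $I_0$ and on finitely many windows.

\begin{proposition}\label{prop:local}
Let $f_0,h_0\in L^2(\R^+)$ vanish outside $S$ and $\Sigma$ respectively, with $\norm{h_0}\leq1$, and let $g=f_0-Hh_0$. Let $\yy$ be a finite family of windows, $B=I_0\cup\bigcup_{J\in\yy}J$, and $h'=\one_{B^c}h_0$. For a window $I$, put
$$
n_I=L|S_I|\Bigl(1+|I|^{-1/2}\sum_{J\in\yy}|J|^{1/2}\Bigr).
$$
Then
$$
\norm{f_0}_I^2\leq Ce^{Cn_I}\Bigl(q_I\norm{h'}^2+n_I\norm{Hh'}_{3I}^2+e^{-2M}q_I+\norm{g}_{3I}^2\Bigr).
$$
\end{proposition}

\begin{proof}
Let $\Omega=\Omega(I,I_0)\cup\bigcup_{J\in\yy}\Omega(I,J)$. By Lemma \ref{lem:meas}, $|S_I||\Omega|\leq Cn_I$. The function $w=\chi_If_0$, regarded as a function on $\R$, vanishes outside $S_I$. By \eqref{eq:naz2},
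$$
\norm{f_0}_I\leq\norm{w}\leq Ce^{Cn_I}\norm{(1-Q_\Omega)w}_{S_I}.
$$
We write $w=\chi_IH(\one_Bh_0)+\chi_IHh'+\chi_Ig$ and estimate the three contributions.

Since $h_0$ is integrable, $\chi_IH(\one_Bh_0)=\int_{B\cap\Sigma}h_0(y)\chi_Iu_y\d y$. Lemma \ref{lem:spec} and the Cauchy-Schwarz inequality give
$$
\norm{(1-Q_\Omega)(\chi_IH(\one_Bh_0))}_{S_I}^2\leq e^{-2M}q_I.
$$
Next, $\norm{\chi_IHh'}_{S_I}^2\leq q_I\norm{h'}^2$, because $k^2\leq b$ and $h'$ vanishes outside $\Sigma$. Moreover,
$$
\norm{Q_\Omega(\chi_IHh')}_{S_I}^2\leq|S_I||\Omega|\,\norm{\chi_IHh'}^2\leq Cn_I\norm{Hh'}_{3I}^2.
$$
Finally, $\norm{(1-Q_\Omega)(\chi_Ig)}\leq\norm{g}_{3I}$.
\end{proof}

\section{The annihilation constant of a pair of sets of finite measure}

\subsection{The upper bound}

\begin{proof}[Proof of the upper bound in Theorem A]
After a dilation, we may assume that $|S|=|\Sigma|=a=\sqrt N$. Let $\norm{f}=1$, $h=Hf$ and
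$$
\eps=\norm{f}_{S^c}+\norm{h}_{\Sigma^c}.
$$
We use the windows of Section 3, with $M$ to be chosen at the end. Put $f_0=\one_Sf$, $h_0=\one_\Sigma h$ and $g=f_0-Hh_0$. Then $\norm{g}\leq\eps$ and $h_0-Hf_0=-Hg$, so the roles of $(f_0,S)$ and $(h_0,\Sigma)$ are symmetric.

Give each window the mass $m(I)=|I|^{1/2}$, and let $s(I)=|S_I||I|^{-1/2}$. By bounded overlap, $\int s\d m=\sum_I|S_I|\leq Ca$. Lemma \ref{lem:level} with $\rho=1$ yields families of windows $\xx_j$ and numbers $s_j$. The same construction with $\Sigma$ in place of $S$ yields families $\yy_j$. The masses $m(I)$ are bounded below, so all these families are finite, and they are empty for large $j$. Define
$$
F_j=\sum_{I\notin\xx_j}\norm{f_0}_I^2,\qquad G_j=\sum_{J\notin\yy_j}\norm{h_0}_J^2,\qquad Z_j=F_j+G_j,
$$
where the sums run over windows. Since $f_0=0$ on every window with $s(I)=0$, and likewise for $h_0$,
$$
Z_{-\infty}=0,\qquad Z_{+\infty}=\norm{f_0}_{[L,\infty)}^2+\norm{h_0}_{[L,\infty)}^2.
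$$

Fix $j$, and let $\sum'$ denote summation over $I\in\xx_j\setminus\xx_{j+1}$. To each of these windows we apply Proposition \ref{prop:local} with $\yy=\yy_j$. The function $h'$ is the same for all of them, and $\norm{h'}^2=G_j$. As $s(I)\leq s_j$ and $m(\yy_j)\leq2^{-j}$, we have $n_I\leq\nu_j$, where
$$
\nu_j=L2^{-j}s_j+L{\sum}'|S_I|.
$$
By bounded overlap and unitarity, $\sum'\norm{Hh'}_{3I}^2\leq CG_j$. With $t_j=\nu_j+\sum'q_I$, we obtain
\begin{equation}\label{eq:step}
F_{j+1}-F_j\leq Ce^{Ct_j}\Bigl(t_jG_j+e^{-2M}t_j+{\sum}'\norm{g}_{3I}^2\Bigr).
\end{equation}
Each window occurs for at most one value of $j$. Lemmas \ref{lem:level} and \ref{lem:b} therefore give
$$
\sum_jt_j\leq C(La+W),\qquad\sum_j{\sum}'\norm{g}_{3I}^2\leq C\eps^2.
$$
The symmetric argument bounds $G_{j+1}-G_j$ in terms of $F_j$. Adding this bound to \eqref{eq:step} and using Lemma \ref{lem:iter}, we get
$$
Z_{+\infty}\leq Ce^{C(La+W)}(e^{-2M}+\eps^2).
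$$
In particular, $\tau=\norm{h}_{[L,\infty)}$ satisfies $\tau\leq Ce^{C(La+W)}(e^{-M}+\eps)$.

It remains to deal with $I_0$. The function $u=H(\one_{I_0}h)$ satisfies $\norm{f-u}=\tau$. By Lemma \ref{lem:ls},
$$
1-\tau\leq\norm{u}\leq2e^{4La}(\eps+\tau).
$$
Hence, for an absolute constant $C_3$ and every $M\geq2$,
\begin{equation}\label{eq:final}
1\leq C_3e^{C_3(La+W)}(e^{-M}+\eps).
\end{equation}

We now take $M=\lceil K(1+W)\rceil$, where $K\geq2$ is a large absolute constant. Then
$$
La=M^{1/3}\beta^{1/6}N^{1/2}\leq M^{1/3}\bigl(|\alpha|^{1/4}N^{3/4}\bigr)^{2/3}+(MN)^{1/2}\leq2K^{-1/2}M,
$$
and $W\leq M/K$. For $K$ large enough, $C_3e^{C_3(La+W)}\leq e^M/2$. Then \eqref{eq:final} gives $\eps\geq e^{-M}$, so the annihilation constant is at most $e^M\leq Ce^{CW}$.
\end{proof}

\subsection{The lower bound}

The annihilation constant increases with the sets and is always at least $1/2$. The lower bound will be obtained with $S=\Sigma$ an interval.

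\begin{proof}[Proof of the lower bound in Theorem A]
Assume first that $N=a^2\geq4(\alpha+1)$, so that $W\leq2N$. The function $f(x)=x^{\alpha+1/2}e^{-x^2/2}$ satisfies $Hf=f$, and
$$
\norm{f}_{(a,\infty)}^2\leq e^{-a^2/2}\int_0^\infty x^{2\alpha+1}e^{-x^2/2}\d x=2^{\alpha+1}e^{-N/2}\norm{f}^2\leq e^{-N/4}\norm{f}^2.
$$
Thus the constant for $S=\Sigma=[0,a]$ is at least $\frac12e^{N/8}$.

Assume next that $\alpha\geq1$ and $N\leq\alpha$, so that $W\leq2\alpha^{1/4}N^{3/4}$. Let $\mm f(s)=\int_0^\infty f(x)x^{-1/2+is}\d x$ be the Mellin transform, which is a multiple of an isometry. By \cite[\S13.24]{Wa},
$$
\mm(Hf)(s)=e^{i\theta(s)}\mm f(-s),\qquad e^{i\theta(z)}=2^{iz}\,\frac{\Gamma\bigl(\frac{\alpha+1+iz}2\bigr)}{\Gamma\bigl(\frac{\alpha+1-iz}2\bigr)}.
$$
Here $\theta$ is odd, real on $\R$, and holomorphic for $|\Im z|<\alpha+1$. With $\psi=\Gamma'/\Gamma$,
$$
\theta'(z)=\log2+\tfrac12\psi\bigl(\tfrac{\alpha+1+iz}2\bigr)+\tfrac12\psi\bigl(\tfrac{\alpha+1-iz}2\bigr).
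$$
Since $\psi(t)\leq\log t$, the number $R=e^{\theta'(0)/2}$ is at most $\sqrt{2\alpha}$. The series $\psi''(w)=-2\sum_{n\geq0}(w+n)^{-3}$ shows that $|\theta'''(z)|\leq C\alpha^{-2}$ for $|\Im z|\leq\alpha/2$. As $\theta''(0)=0$, the function $\theta_0(z)=\theta(z)-\theta'(0)z$ satisfies
\begin{equation}\label{eq:theta}
|\Im\theta_0(s-i\tau)|\leq C\alpha^{-2}|\tau|(s^2+\tau^2)\qquad(s\in\R,\ |\tau|\leq\alpha/2).
\end{equation}

Let $r=\frac14\sqrt{N/\alpha}$ and $\rho=c_1\alpha r^{-1/2}$, where $c_1$ is a small absolute constant. Take $f(x)=x^{-1/2}\exp(-\rho\log^2(x/R))$ and $h=Hf$. Then
$$
\mm f(s)=\sqrt{\pi/\rho}\,R^{is}e^{-s^2/(4\rho)},\qquad\mm h(s)=e^{i\theta_0(s)}\mm f(s).
$$
For $\tau=\pm\rho r$ and $c_1$ small, we have $|\tau|\leq\alpha/2$, and the right-hand side of \eqref{eq:theta} is at most $(s^2+\tau^2)/(8\rho)$. Applying Plancherel's theorem on the line $\Im z=-\tau$, we obtain
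$$
\norm{(y/R)^\tau h}\leq2e^{3\tau^2/(8\rho)}\norm{f}.
$$
The same bound holds with $f$ in place of $h$. So both $f$ and $h$ have norm at most $4e^{-\rho r^2/2}\norm{f}$ outside the interval $[Re^{-r},Re^r]$. This interval has length at most $4r\sqrt\alpha=\sqrt N$, and $\rho r^2=c_1\alpha^{1/4}N^{3/4}/8$. The lower bound follows in this case.

If $\alpha\geq1$ and $\alpha\leq N\leq4(\alpha+1)$, then $W\leq C\alpha$, and we use the case $N=\alpha$. If $\alpha<1$ and $N\leq4(\alpha+1)$, then $W\leq C$ and there is nothing to prove.
\end{proof}

\subsection{The weighted measure}

\begin{proof}[Proof of Theorem B]
Put $u=\alpha+1\geq1/2$ and $P=(\mu_\alpha(S)\mu_\alpha(\Sigma))^{1/(2u)}$. The density of $\mu_\alpha$ is nondecreasing, so
$$
\mu_\alpha(S)\geq\mu_\alpha([0,|S|])=\frac{(2\pi|S|^2)^u}{2u}.
$$
It follows that $P\geq2\pi(2u)^{-1/u}|S||\Sigma|\geq|S||\Sigma|$.

Since $|j_\alpha|\leq2^{-\alpha}/\Gamma(u)$, the Hilbert-Schmidt norm of $\one_\Sigma\ff_\alpha\one_S$ is at most $2^{-\alpha}P^u/\Gamma(u)$. By Stirling's formula, this is at most $1/2$ if $P\leq c_2u$, where $c_2>0$ is absolute. In that case
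$$
\norm{f}_{L^2_\alpha}\leq\norm{\ff_\alpha(f)}_{L^2_\alpha(\Sigma^c)}+\norm{f}_{L^2_\alpha(S^c)}+\tfrac12\norm{f}_{L^2_\alpha},
$$
and $C_\alpha(S,\Sigma)\leq2$. If $P>c_2u$, then $|\alpha|\leq CP$. Hence $W(\alpha,|S||\Sigma|)\leq CP$, and Theorem A applies.
\end{proof}

\begin{remark}
For $S=\Sigma=[0,a]$ we have $P\leq2\pi a^2$. The Gaussian used above gives $C_\alpha(S,\Sigma)\geq\frac12e^{P/8}$ as soon as $P\geq4(\alpha+1)$. So Theorem B is optimal, up to the value of $C$, in this range.
\end{remark}

\section{Results for the Euclidean Fourier transform}

\subsection{Tensor products}

Let $X$ be a Euclidean space or $\R^+$, with Lebesgue measure. We say that a unitary operator $U$ on $L^2(X)$ is \emph{$K$-admissible} if it is given on $L^1\cap L^2$ by a kernel bounded by $K$, and if
$$
\norm{u}\leq Ke^{K|A||B|}\bigl(\norm{u}_{A^c}+\norm{Uu}_{B^c}\bigr)
$$
for all $u$ and all sets $A,B$ of finite measure. Then $U^{-1}$ is also $K$-admissible. The Fourier transform on $\R$ is admissible by \eqref{eq:naz}, and so is $H_0$ by Theorem A.

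\begin{proposition}\label{prop:tensor}
Let $U_1,U_2$ be $K$-admissible and let $U=U_1\otimes U_2$. There is a constant $K'$, depending only on $K$, such that for all sets $S,\Sigma$ of finite measure and all $f$,
$$
\norm{f}\leq K'e^{K'(|S||\Sigma|)^{1/2}}\bigl(\norm{f}_{S^c}+\norm{Uf}_{\Sigma^c}\bigr).
$$
\end{proposition}

\begin{proof}
In this proof the constants $C$ depend on $K$. Let $U_0$ be $K$-admissible, $v=U_0u$ and $n=|A||B|$. The bound on the kernel gives $\norm{v}_B\leq K\sqrt n\,\norm{u}+\norm{u}_{A^c}$. Combining this with the admissibility inequality, we get
\begin{equation}\label{eq:row}
\norm{v}_B^2\leq Ce^{Cn}\bigl(n\norm{v}_{B^c}^2+\norm{u}_{A^c}^2\bigr).
\end{equation}

We may assume that $|S|,|\Sigma|>0$. Let $h=Uf$ and $\eps^2=\norm{f}_{S^c}^2+\norm{h}_{\Sigma^c}^2$. Consider the partial transform $g=(1\otimes U_2)f$. For almost all $x_1$ and $y_2$,
$$
g(x_1,\cdot)=U_2f(x_1,\cdot),\qquad g(\cdot,y_2)=U_1^{-1}h(\cdot,y_2).
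$$
Let $s(x_1)=|\{x_2:(x_1,x_2)\in S\}|$ and $\sigma(y_2)=|\{y_1:(y_1,y_2)\in\Sigma\}|$. Apply Lemma \ref{lem:level} to $s$ with $\rho=|S|^{1/2}$, obtaining $X_j$ and $s_j$. Apply it to $\sigma$ with $\rho=|\Sigma|^{1/2}$, obtaining $Y_j$ and $\sigma_j$. Then
$$
t_j=s_j|Y_j|+\sigma_j|X_j|\qquad\text{satisfies}\qquad\sum_jt_j\leq8(|S||\Sigma|)^{1/2}.
$$

Let $Z_j$ be the integral of $|g|^2$ over the complement of $X_j\times Y_j$. Then $Z_{+\infty}=\norm{f}^2$. Moreover $Z_{-\infty}\leq\eps^2$, because the integral of $|g|^2$ over $\{s(x_1)=0\}$ is at most $\norm{f}_{S^c}^2$, and its integral over $\{\sigma(y_2)=0\}$ is at most $\norm{h}_{\Sigma^c}^2$.

The set $(X_j\times Y_j)\setminus(X_{j+1}\times Y_{j+1})$ is covered by
$$
(X_j\setminus X_{j+1})\times Y_j\qquad\text{and}\qquad X_j\times(Y_j\setminus Y_{j+1}).
$$
For $x_1\in X_j\setminus X_{j+1}$, apply \eqref{eq:row} to $v=g(x_1,\cdot)$, with $A$ the corresponding section of $S$ and $B=Y_j$. Here $n\leq t_j$, and $\{x_1\}\times B^c$ lies outside $X_j\times Y_j$. Integrate in $x_1$, and treat the second set in the same way using $U_1^{-1}$. This gives
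$$
Z_{j+1}-Z_j\leq Ce^{Ct_j}(t_jZ_j+R_j),
$$
where $R_j$ is the integral of $|f|^2$ over $S^c\cap\{x_1\in X_j\setminus X_{j+1}\}$ plus the integral of $|h|^2$ over $\Sigma^c\cap\{y_2\in Y_j\setminus Y_{j+1}\}$. Since $\sum R_j\leq\eps^2$, Lemma \ref{lem:iter} completes the proof.
\end{proof}

\begin{proof}[Proof of the first part of Theorem C]
We argue by induction on $d$, starting from \eqref{eq:naz}. If the Fourier transform on $\R^{d-1}$ is admissible, Proposition \ref{prop:tensor} gives the required inequality on $\R^d=\R\times\R^{d-1}$. Since $\sqrt t\leq1+t$, the Fourier transform on $\R^d$ is then admissible too.
\end{proof}

\subsection{Radial sets}

For $S\subset\R^+$, write $S_d=\{x\in\R^d:|x|\in S\}$. We use Bochner's identity \cite[Chapter IV]{SW}: if $Y$ is a spherical harmonic of degree $l$ and $F(r\omega)=r^{(1-d)/2}f(r)Y(\omega)$, then
\begin{equation}\label{eq:bochner}
\widehat F(r\omega)=(-i)^l\,r^{(1-d)/2}\,H_{d/2-1+l}f(r)\,Y(\omega).
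\end{equation}
To treat arbitrary functions we need a bound that is uniform in $l$.

\begin{corollary}\label{cor:area}
If $2\alpha$ is a nonnegative integer, the annihilation constant of $(S,\Sigma)$ for $H_\alpha$ is at most
$$
C\exp\Bigl(C\Bigl(\int_Sx\d x\int_\Sigma y\d y\Bigr)^{1/2}\Bigr).
$$
\end{corollary}

\begin{proof}
If $\alpha$ is an integer, apply the first part of Theorem C in $\R^2$ to $(S_2,\Sigma_2)$, and use \eqref{eq:bochner} with $l=\alpha$.

If $\alpha=l+1/2$, use \eqref{eq:bochner} in $\R^3$, with $Y$ the harmonic of degree $l$ that is invariant under rotations about the $x_3$-axis. Then $F(x',x_3)=|x'|^{-1/2}\Phi(|x'|,x_3)$ and $\norm{F}^2=2\pi\norm{\Phi}^2$. On $\Phi$, the Fourier transform of $\R^3$ acts as the tensor product of $H_0$ with the Fourier transform of $\R$. The set $S_3$ corresponds to a subset of $\R^+\times\R$ of area $\pi\int_Sx\d x$, and similarly for $\Sigma_3$. Proposition \ref{prop:tensor} gives the result.
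\end{proof}

\begin{proof}[Proof of the second part of Theorem C]
Denote the two radial sets by $S_d$ and $\Sigma_d$. Let $a$ be the radius of the ball of measure $|S_d|$, so that $\int_Sr^{d-1}\d r=a^d/d$. As $d\geq2$,
$$
\int_Sr\d r\leq\frac{a^2}2+a^{2-d}\int_Sr^{d-1}\d r\leq a^2=C_d|S_d|^{2/d}.
$$
The same holds for $\Sigma$. Expand $F$ in an orthonormal basis of spherical harmonics. By \eqref{eq:bochner} and Corollary \ref{cor:area}, every component satisfies the required inequality, with the same constant. The components are orthogonal on each radial set, so we may square these inequalities and add them.
\end{proof}

Ghobber and Jaming \cite[Section 4]{GJ1} proved that, if $|S|$ and $|\Sigma|$ are finite, no nonzero function has support in $S_d$ and spectrum in $\Sigma_d$. They asked whether such a pair is strongly annihilating. The lower bound in Theorem A shows that it need not be.

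\begin{example}
Let $d\geq2$. For each $n\geq1$, apply the lower bound with $N=4^{-n}$ and $\alpha=d/2-1+l$, where $l$ is large. We get an interval $T_n$ of length at most $2^{-n}$ such that $(T_n,T_n)$ has annihilation constant at least $n$ for $H_\alpha$. The set $S=\bigcup_nT_n$ has measure at most $1$. By \eqref{eq:bochner}, the pair $(S_d,S_d)$ is not strongly annihilating for the Fourier transform.
\end{example}

\begin{remark}
For general sets in dimension $d\geq3$, a gap remains between the exponent $1/2$ of Theorem C and the conjectured exponent $1/d$. The proof of Proposition \ref{prop:tensor} uses the fact that the loss at step $j$ is $e^{Ct_j}$, where $\sum t_j$ is controlled by the measures of the sets. Inserting a bound with a smaller exponent for one factor leads to a sum of fractional powers of the $t_j$, which those measures do not control.
\end{remark}

\end{document}
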